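\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}

\title[The spectrum of the $p$-Laplacian near $p=2$]{The spectrum of the $p$-Laplacian near $p=2$: exhaustion, multiplicity and unique continuation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the Dirichlet spectrum of the $p$-Laplacian below any fixed level, in any dimension $N\ge2$, for $p$ sufficiently close to $2$. On a generic domain this part of the spectrum consists exactly of the variational eigenvalues, and each has only one eigenfunction up to scaling. On a ball or a spherical shell we obtain
$$\lambda_2(p)=\dots=\lambda_{N+1}(p)<\lambda_{N+2}(p),$$
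and every second eigenfunction is odd with an equatorial nodal set. On a square we obtain $\lambda_2(p)<\lambda_3(p)$ for $p\ne2$. These results follow from a reduction to an explicit function on a finite-dimensional sphere. The reduction rests on a quantitative unique continuation theorem, which also gives Courant's nodal bound.
\end{abstract}

\maketitle

\section{Introduction and main results}

Throughout, $\Omega\subset\R^N$, $N\ge2$, is a bounded domain with smooth boundary or a rectangular box. We study the problem
\begin{equation}\label{D}
-\Delta_pu=\lambda|u|^{p-2}u\quad\text{in }\Omega,\qquad u\in W_0^{1,p}(\Omega)\setminus\{0\}.
\end{equation}
Its \emph{variational eigenvalues} are
$$
\lambda_k(p)=\inf_{\mathcal A}\max_{u\in\mathcal A}\int_\Omega|\nabla u|^p\,dx,
$$
where $\mathcal A$ runs over the compact symmetric subsets of $\{u\in W^{1,p}_0(\Omega):\|u\|_p=1\}$ of Krasnosel'ski\u{\i} genus at least $k$, see \cite{GP}. The eigenvalue $\lambda_1(p)$ is simple, and there is no eigenvalue between $\lambda_1(p)$ and $\lambda_2(p)$ \cite{AT}. We address three questions about what comes next.

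The first is whether the $\lambda_k(p)$ exhaust the spectrum, as they do for $p=2$ and for $N=1$. Negative answers were found by Binding and Rynne \cite{BR} for problems with a weight or a potential. Bobkov \cite{B1} recently gave one for \eqref{D} itself, on rectangles close to a square and with $p$ close to $2$. In the positive direction, we know of no earlier example with $N\ge2$ and $p\neq2$ in which the spectrum has been determined beyond $\lambda_2(p)$.

The second concerns multiplicity and symmetry. Let $\Omega$ be radially symmetric, and let $\tau_1(p)$ be the first eigenvalue of $\Omega\cap\{x_N>0\}$. Odd reflection makes $\tau_1(p)$ an eigenvalue of $\Omega$. Audoux, Bobkov and Parini \cite{ABP} proved that
$$
\lambda_2(p)\le\dots\le\lambda_{N+1}(p)\le\tau_1(p).
$$
They left open whether $\lambda_2(p)=\tau_1(p)$ and whether $\tau_1(p)<\lambda_{N+2}(p)$. They also asked whether $\lambda_2(p)<\lambda_3(p)$ on a square when $p\ne2$, as the computations in \cite{YZ} suggest. For the ball it is known that second eigenfunctions are not radial \cite{ADS}.

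The third is unique continuation. In the plane it was recently established by Mercuri \cite{M1,M2}. For $N\geq3$ and $p\ne2$ it was not known even for second eigenfunctions, see \cite{B2}. Without it, the general form of Courant's theorem allows $2k-2$ nodal domains instead of $k$ \cite{DR}.

We answer these questions for $p$ in a neighbourhood of $2$. The neighbourhood depends on $\Omega$ and on the part of the spectrum considered. It is not explicit, and we make no claim outside it.

\begin{thm}\label{exh}
Assume that $\lambda_1(2),\dots,\lambda_k(2)$ are simple, and let $\lambda_k(2)<\Lambda<\lambda_{k+1}(2)$. Then, for $p$ close to $2$, the eigenvalues of \eqref{D} in $(0,\Lambda]$ are exactly
$$\lambda_1(p)<\lambda_2(p)<\dots<\lambda_k(p),$$
and each of them has only one eigenfunction up to scaling.
\end{thm}

The assumption holds for all $k$ on a generic smooth domain \cite{U}. It also holds on every box whose sides $a_i$ have rationally independent $a_i^{-2}$.

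\begin{thm}\label{ball}
Let $\Omega\subset\R^N$, $N\ge2$, be a ball or a spherical shell. Then, for $p$ close to $2$,
$$
\lambda_2(p)=\dots=\lambda_{N+1}(p)=\tau_1(p)<\lambda_{N+2}(p),
$$
and this eigenvalue is isolated. Its eigenfunction is unique up to rotation and scaling. It is odd with respect to a hyperplane through the centre, and its nodal set is the section of $\Omega$ by this hyperplane.

If $\Omega$ is a disc, then for every $\Lambda$ and all $p$ close to $2$ each eigenvalue in $(0,\Lambda]$ is variational and has one eigenfunction up to rotation and scaling. Its multiplicity in the sequence $\{\lambda_k(p)\}$ is the same as for $p=2$.
\end{thm}

\begin{thm}\label{square}
Let $\Omega$ be a square. Then $\lambda_2(p)<\lambda_3(p)$ for all $p\ne2$ close to $2$.
\end{thm}

The splitting of the double eigenvalue of the square was studied in \cite{B1} with the help of numerical quadrature. The proof below uses a computation in closed form.

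These theorems come from a description of all eigenfunctions near an arbitrary eigenvalue $\mu$ of the Laplacian. Let $E$ be its eigenspace, $S$ the unit $L^2$-sphere of $E$, and $P$ the orthogonal projection onto $E$. Fix $\varepsilon_0>0$ so that $[\mu-\varepsilon_0,\mu+\varepsilon_0]$ contains no other eigenvalue of the Laplacian. Set
$$
\E_p=\{(\lambda,u)\text{ solving \eqref{D}}:\ |\lambda-\mu|\le\varepsilon_0,\ Pu\in S\}.
$$
For $p$ close to $2$, every eigenfunction with $|\lambda-\mu|\le\varepsilon_0$ can be normalized in this way, by Lemma~\ref{comp} below. Define
$$
G(\varphi)=\int_\Omega\bigl(|\nabla\varphi|^2\log|\nabla\varphi|-\mu\varphi^2\log|\varphi|\bigr)dx,\qquad\varphi\in E\setminus\{0\}.
$$
We shall see that $G$ is of class $C^2$.

\begin{thm}\label{red}
The following assertions hold.
\begin{enumerate}
\item[(a)] For $p$ close to $2$, the map $(\lambda,u)\mapsto Pu$ is injective on $\E_p$.
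\item[(b)] Let $p_n\to2$, $p_n\neq2$, $(\lambda_n,u_n)\in\E_{p_n}$ and $Pu_n\to\varphi$. Then $\varphi$ is a critical point of $G|_S$, and $\lambda_n=\mu+(p_n-2)G(\varphi)+o(|p_n-2|)$.
\item[(c)] Every nondegenerate critical point of $G|_S$ has a neighbourhood $W\subset S$ such that, for $p\ne2$ close to $2$, exactly one $(\lambda,u)\in\E_p$ satisfies $Pu\in W$.
\end{enumerate}
In particular, if $G|_S$ is a Morse function and $p\ne2$ is close to $2$, then $\E_p$ is finite and in bijection with the set of critical points of $G|_S$.
\end{thm}

Theorem~\ref{red} does not follow from a direct use of the implicit function theorem. The coefficients $|\nabla u|^{p-2}$ and $|u|^{p-2}$ of the linearized equation vanish or blow up on the critical and nodal sets of $u$, however small $|p-2|\neq0$ is. Convergence of $u$ in $C^1$ does not control them there. The control is provided by the next result.

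\begin{thm}\label{ucp}
For every $\Lambda>0$ there are $\delta,\sigma,d,C>0$ with the following property. If $|p-2|<\delta$ and $(\lambda,u)$ solves \eqref{D} with $\lambda\le\Lambda$ and $\|u\|_2=1$, then
\begin{gather}
\sup_{\Omega\cap B_r(x)}|u|\ge C^{-1}r^d\quad\text{for all }x\in\overline\Omega,\ 0<r\le1,\label{order}\\
\int_\Omega\bigl(|u|^{-\sigma}+|\nabla u|^{-\sigma}\bigr)dx\le C.\label{neg}
\end{gather}
If moreover $\lambda=\lambda_k(p)$, then $u$ has at most $k$ nodal domains.
\end{thm}

Two ideas are taken from other problems. Propagating a doubling inequality to small scales by harmonic approximation is a known technique in homogenization, see Lin and Shen \cite{LS}. Here it works at every scale because $\Delta_p$ is homogeneous, and we apply it to $\nabla u$ as well as to $u$. Deducing symmetry from the injectivity of a projection onto an eigenspace is due to Bonheure, Bouchez, Grumiau and Van Schaftingen \cite{BBGV}, for the nearly linear Lane--Emden equation. For positive solutions, negative powers of the gradient were estimated by Damascelli and Sciunzi \cite{DS}, and Brasco and Lindgren \cite{BL} used such estimates in a linearization argument. Those estimates need a right-hand side of one sign, so they do not apply near a nodal set.

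Section~\ref{pre} collects the facts we use on regularity and on variational eigenvalues. Section~\ref{proofs} contains the proofs, and Section~\ref{final} lists some open questions.

\section{Preliminaries}\label{pre}

We always take $p\in[3/2,5/2]$ and write $j_p(\xi)=|\xi|^{p-2}\xi$, both for scalars and for vectors. The $L^2(\Omega)$ scalar product is $\langle\cdot,\cdot\rangle$, and
$$X=\{u\in C^1(\overline\Omega):u=0\text{ on }\partial\Omega\}.$$

\subsection{Regularity and reflection}

Let $\Delta_{p,g}$ denote the $p$-Laplacian of a Riemannian metric $g$.

\begin{lem}\label{reg}
Let $g$ be a metric on $B_2\subset\R^N$ with $K^{-1}I\le g\le KI$ and Lipschitz constant at most $K$. Let $v\in W^{1,p}_{\rm loc}(B_2)$ solve $-\Delta_{p,g}v=f$, where $|f|\le K(1+|v|^{p-1})$ and $\|v\|_{L^1(B_2)}\le K$. Then $\|v\|_{C^{1,\beta}(B_\rho)}\le C$ for $\rho<2$, with $\beta>0$ and $C$ depending only on $N,K,\rho$.
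\end{lem}

The local bound for $v$ is given by Moser iteration \cite{S}, with constants that are uniform for our range of $p$. The gradient estimate is \cite[Theorem~1.7]{L}, whose constants depend on $p$ only through a lower and an upper bound for $p-1$.

We remove the boundary by reflection. Near a smooth boundary, use normal coordinates $(x',t)$, in which the Euclidean metric is $dt^2+h(x',t)$. Extend $h$ evenly in $t$, and extend functions oddly. The extended metric $g$ is Lipschitz. A solution $u\in W^{1,p}_0(\Omega)$ of $-\Delta_pu=f$ extends to a solution of $-\Delta_{p,g}u=f$, as one sees by splitting a test function into its even and odd parts. For a box, reflect oddly across the faces.

Fix finitely many interior and reflected charts, each with a closed cube in its interior, so that the cubes cover $\overline\Omega$. By Lemma~\ref{reg}, solutions $u\in W^{1,p}_0(\Omega)$ of $-\Delta_pu=f$ with $|f|\le K(1+|u|^{p-1})$ and $\|u\|_1\le K$ are bounded in $C^{1,\beta}(\overline\Omega)$, uniformly in $p$. This gives the following lemma at once.

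\begin{lem}\label{comp}
Let $p_n\to2$, and let $(\lambda_n,u_n)$ solve \eqref{D} for $p=p_n$, with $\lambda_n\le\Lambda$ and $\|u_n\|_2=1$. Then a subsequence converges in $\R\times X$ to an eigenpair of the Laplacian.
\end{lem}

For $x$ in one of the fixed cubes, put $u^x(y)=u(x+g(x)^{-1/2}y)$. In the variable $y$ the metric equals $I$ at the origin. With $\nabla^0v=v$ and $\nabla^1v=\nabla v$, define
$$
H_k(u;x,r)=\Bigl(\frac1{|B_r|}\int_{B_r}|\nabla^ku^x|^2dy\Bigr)^{1/2},\qquad k=0,1.
$$
Below, $x$ always denotes a point of one of these cubes, and $r$ is small enough for the relevant balls to stay in the chart.

\subsection{The eigenvalue problem}

\begin{lem}\label{lin}
For every $\Lambda$ there are $c_0,D,R>0$ such that $H_k(\varphi;x,r)\ge c_0r^D$ for $k=0,1$, all $x$, all $r\le R$, and all eigenfunctions $\varphi$ of the Laplacian with $\|\varphi\|_2=1$ and eigenvalue at most $\Lambda$.
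\end{lem}

\begin{proof}
These eigenfunctions form a compact set, and none of them vanishes on an open set. Hence $H_0(\varphi;x,r)$ is bounded below for each fixed $r$. For Lipschitz metrics, Garofalo and Lin \cite{GL} proved that $H_0(\varphi;x,2r)\le CH_0(\varphi;x,r)$ for small $r$. Their constant depends only on the metric, on $\Lambda$, and on the ratio of the norms of $\varphi$ on two fixed concentric balls. Iteration proves the case $k=0$.

Now test the equation with $\eta^2\varphi$, where $\eta$ is a cut-off function. Since the eigenvalue is at least $\lambda_1(2)>0$, this gives $H_0(\varphi;x,r/2)\le Cr^{-1}H_1(\varphi;x,r)$. The case $k=1$ follows after increasing $D$.
\end{proof}

We also use three standard facts. The first is proved in \cite{P,DM}. The other two follow from the equivariant deformation lemma \cite{GP,Sz}.
\begin{enumerate}
\item[(V1)] On a Lipschitz domain, $p\mapsto\lambda_k(p)$ is continuous.
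\item[(V2)] If $\lambda_k(p)=\lambda_{k+1}(p)$, the compact set of normalized eigenfunctions of this eigenvalue has genus at least $2$.
\item[(V3)] A set $\mathcal A$ that attains the infimum defining $\lambda_k(p)$ contains an eigenfunction.
\end{enumerate}

\section{Proofs of the main results}\label{proofs}

We first prove Theorem~\ref{ucp}. We then use it to pass to the limit in the equation for the difference of two eigenfunctions, which leads to Theorem~\ref{red}. Theorems~\ref{exh}--\ref{square} are deduced last.

\subsection{Unique continuation}

\begin{lem}\label{step}
Let $\Lambda>0$ and $d\in\mathbb N+\frac12$. There is $r_0>0$ with the following property. Let $|p-2|\le r_0$, let $u$ be an eigenfunction with eigenvalue at most $\Lambda$, and let $r\le r_0$ and $k\in\{0,1\}$. If
$$0<H_k(u;x,2r)\le2^dH_k(u;x,r),$$
then
\begin{enumerate}
\item[(i)] $H_k(u;x,r)\le2^dH_k(u;x,r/2)$;
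\item[(ii)] $B_r$ contains a ball of radius $r_0r$ on which $|\nabla^ku^x|\ge\frac12H_k(u;x,r)$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that the statement fails for $r_0=1/n$, with data $p_n,\lambda_n,u_n,x_n,r_n$. We may assume that $k$ is fixed, and that the same one of (i), (ii) fails for all $n$. Put $h_n=H_k(u_n;x_n,r_n)$ and
$$
v_n(y)=\frac{u_n^{x_n}(r_ny)-a_n}{r_n^kh_n},\qquad y\in B_2.
$$
Here $a_n=0$ if $k=0$, and $a_n$ is the mean of $u_n^{x_n}$ over $B_{2r_n}$ if $k=1$. The mean of $|\nabla^kv_n|^2$ equals $1$ on $B_1$ and is at most $4^d$ on $B_2$. Hence $v_n$ is bounded in $L^2(B_2)$, by the Poincar\'e inequality if $k=1$.

By homogeneity,
$$
-\Delta_{p_n,g_n}v_n=j_{p_n}(m_n+\epsilon_nv_n),\qquad
\epsilon_n=(\lambda_nr_n^{p_n})^{\frac1{p_n-1}}\to0,\qquad m_n=\frac{\epsilon_na_n}{r_n^kh_n}.
$$
The rescaled metrics $g_n$ are uniformly Lipschitz and converge uniformly to $I$.

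The constants $m_n$ are bounded. For $k=0$ they vanish. For $k=1$, test the equation with a fixed nonzero function $0\le\eta\in C_c^\infty(B_2)$. The left-hand side stays bounded, because $\nabla v_n$ is bounded in $L^2$ and $p_n-1\le2$. If $|m_n|\to\infty$ along a subsequence, the absolute value of the right-hand side would be asymptotic to $|m_n|^{p_n-1}\int\eta$, which is unbounded.

By Lemma~\ref{reg}, a subsequence of $v_n$ converges in $C^1_{\rm loc}(B_2)$ to a function $v$ with constant Laplacian. This constant is zero if $k=0$. In both cases $F=\nabla^kv$ is harmonic. Expanding $F$ in homogeneous harmonic polynomials gives
$$
M(\rho):=\frac1{|B_\rho|}\int_{B_\rho}|F|^2=\sum_{l\ge0}c_l\rho^{2l},\qquad c_l\ge0,\quad 0<\rho\le2.
$$
Moreover $M(1)=1$, and $M(2)\le4^d$ by Fatou's lemma.

If (i) fails for all $n$, then $M(1/2)\le4^{-d}$. By the Cauchy--Schwarz inequality,
$$1=M(1)^2\le M(2)M(1/2)\le1.$$
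Equality forces $M(2)=4^d$, and it forces the series to have a single nonzero term. Thus $d$ is an integer, a contradiction.

Finally, since $M(1)=1$, we have $|F|>3/4$ on some ball compactly contained in $B_1$. So (ii) holds for large $n$, which excludes the remaining case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ucp}]
Take $c_0,D,R$ from Lemma~\ref{lin} and a half-integer $d>D$. Take $r_0\le R$ from Lemma~\ref{step}, and set $r_i=2^{-i}r_0$. By Lemma~\ref{reg}, $H_k(u;x,r_0)\le C_0$ for all eigenfunctions under consideration. Fix $n$ so large that
$$\tfrac12c_0r_n^D>2^{-nd}C_0.$$
By Lemmas~\ref{comp} and \ref{lin}, there is $\delta\in(0,r_0)$ such that $|p-2|<\delta$ implies $H_k(u;x,r_n)\ge\frac12c_0r_n^D$ for all $x$ and $k=0,1$.

Consequently, for each $x$ and $k$, the inequality
\begin{equation}\label{dbl}
0<H_k(u;x,r_{i-1})\le2^dH_k(u;x,r_i)
\end{equation}
holds for at least one $i\in\{1,\dots,n\}$. By Lemma~\ref{step}(i) it then holds for all larger $i$. Hence $H_k(u;x,r_i)\ge cr_i^d$ for all $i\ge n$, with $c>0$ independent of $p,u,x$. The case $k=0$ gives \eqref{order}.

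By \eqref{dbl}, Lemma~\ref{step}(ii) applies at every scale $r_i$ with $i\ge n$. Therefore there are an integer $L\ge2$ and constants $\ell_0,c_1>0$ with the following property. If a cube of side $\ell\le\ell_0$ lies in one of our fixed cubes and is divided into $L^N$ equal subcubes, then $|\nabla^ku|\ge c_1\ell^d$ on at least one of the subcubes.

Divide each fixed cube into cubes of a side $\ell_1\leq\ell_0$. Subdivide repeatedly, discarding one such subcube from each remaining cube at each step. This gives
$$
\bigl|\{|\nabla^ku|<c_1(\ell_1L^{-i})^d\}\bigr|\le C(1-L^{-N})^i,\qquad i=0,1,\dots
$$
Thus $|\{|\nabla^ku|<t\}|\le Ct^{2\sigma}$ for some $\sigma>0$ and all $t>0$. This proves \eqref{neg}.

For the nodal bound we argue as in \cite{DR}. Suppose that $\lambda=\lambda_k(p)$ and that $u$ has more than $k$ nodal domains. Consider the normalized linear combinations of the restrictions of $u$ to $k$ of them. They form a set of genus $k$ on which the energy equals $\lambda_k(p)$, see \cite[Section~2.2]{ABP}. By (V3), this set contains an eigenfunction. That eigenfunction vanishes on another nodal domain of $u$, which contradicts \eqref{order}.
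\end{proof}

\subsection{The finite-dimensional reduction}

Every $\psi\in E$ satisfies
\begin{equation}\label{cancel}
\int_\Omega\nabla v\cdot\nabla\psi=\mu\int_\Omega v\psi\qquad\text{for all }v\in X.
\end{equation}
Hence $G$ is homogeneous of degree two, and
$$
\tfrac12G'(\varphi)\psi=\int_\Omega\bigl(\log|\nabla\varphi|\,\nabla\varphi\cdot\nabla\psi-\mu\log|\varphi|\,\varphi\psi\bigr).
$$
Estimate \eqref{neg} with $p=2$ shows that $\log|\varphi|$ and $\log|\nabla\varphi|$ are bounded in $L^2$ for $\varphi\in S$. We may therefore differentiate again, by Fubini's and Vitali's theorems. So $G\in C^2(E\setminus\{0\})$, and with $\nu=\nabla\varphi/|\nabla\varphi|$,
\begin{equation}\label{hess}
\tfrac12G''(\varphi)(\chi,\psi)=\int_\Omega\Bigl(\log|\nabla\varphi|\,\nabla\chi\cdot\nabla\psi+(\nu\cdot\nabla\chi)(\nu\cdot\nabla\psi)-\mu(\log|\varphi|+1)\chi\psi\Bigr).
\end{equation}
At a critical point $\varphi$, the Hessian of $G|_S$ is $G''(\varphi)-2G(\varphi)\langle\cdot,\cdot\rangle$, restricted to $E\cap\varphi^\perp$.

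Define
$$
\ell_p(\xi)=\int_0^1|\xi|^{t(p-2)}\xi\log|\xi|\,dt,\qquad\ell_p(0)=0.
$$
This function is continuous in $(p,\xi)$, and $j_p(\xi)=\xi+(p-2)\ell_p(\xi)$. For $(u,\kappa)\in X\times\R$ define $\Gamma_p(u,\kappa)\in E$ by
$$
\langle\Gamma_p(u,\kappa),\psi\rangle=\int_\Omega\bigl(\ell_p(\nabla u)\cdot\nabla\psi-\mu\ell_p(u)\psi-\kappa j_p(u)\psi\bigr),\qquad\psi\in E.
$$
The map $\Gamma$ is continuous in $(p,u,\kappa)$, and for $\varphi\in E\setminus\{0\}$ we have $\Gamma_2(\varphi,\kappa)=\frac12\nabla G(\varphi)-\kappa\varphi$. If $\lambda=\mu+(p-2)\kappa$, then \eqref{cancel} gives
\begin{equation}\label{gam}
(p-2)\langle\Gamma_p(u,\kappa),\psi\rangle=\int_\Omega\bigl(j_p(\nabla u)\cdot\nabla\psi-\lambda j_p(u)\psi\bigr).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{red}(b)]
By Lemma~\ref{comp}, $\lambda_n\to\mu$ and $u_n\to\varphi$ in $X$. Put $\kappa_n=(\lambda_n-\mu)/(p_n-2)$. By \eqref{gam}, $\Gamma_{p_n}(u_n,\kappa_n)=0$. Pairing this with $\varphi$ shows that $\kappa_n\to\frac12G'(\varphi)\varphi=G(\varphi)$. In the limit, $\frac12\nabla G(\varphi)=G(\varphi)\varphi$.
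\end{proof}

The next proposition is the step that uses \eqref{neg} for $p\ne2$.

\begin{prop}\label{diff}
Let $p_n\to2$ with $p_n\ne2$. Let $(\lambda_n,u_n)$ and $(\lambda_n',v_n)$ be distinct elements of $\E_{p_n}$ such that $Pu_n\to\varphi$ and $Pv_n\to\varphi$. Fix $s>2$ with $(N-2)s<2N$. Then a subsequence of
$$w_n=\frac{u_n-v_n}{\|u_n-v_n\|_s}$$
converges in $L^s$ to a nonzero function $w\in E\cap\varphi^\perp$. This function belongs to the kernel of the Hessian of $G|_S$ at $\varphi$.
\end{prop}

\begin{proof}
Note that $u_n\ne v_n$, since an eigenfunction determines its eigenvalue. Both sequences converge to $\varphi$ in $X$. Subtracting the two equations, we get for all $\psi\in X$
\begin{equation}\label{weq}
\int_\Omega A_n\nabla w_n\cdot\nabla\psi=\lambda_n\int_\Omega b_nw_n\psi+\theta_n\int_\Omega j_{p_n}(v_n)\psi,
\end{equation}
where $\theta_n=(\lambda_n-\lambda_n')/\|u_n-v_n\|_s$ and
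$$
A_n=\int_0^1Dj_{p_n}\bigl(\nabla u_n+t(\nabla v_n-\nabla u_n)\bigr)dt,\qquad
b_n=\int_0^1j_{p_n}'\bigl(u_n+t(v_n-u_n)\bigr)dt.
$$

\emph{Step 1: the coefficients.} We claim that for every $r<\infty$ the matrices $A_n^{-1}$ are bounded in $L^r$ for large $n$, and that
\begin{equation}\label{coef}
\frac{A_n-I}{p_n-2}\to\log|\nabla\varphi|\,I+\nu\otimes\nu,\qquad
\frac{b_n-1}{p_n-2}\to\log|\varphi|+1\qquad\text{in }L^r.
\end{equation}
Fix $0<\gamma<\min\{1,\sigma/r\}$, with $\sigma$ from \eqref{neg}. For vectors $\xi\ne0$ and $\zeta$,
\begin{equation}\label{seg}
\int_0^1|\xi+t\zeta|^{-\gamma}dt\le C_\gamma|\xi|^{-\gamma}.
\end{equation}
This is clear if $|\zeta|\le|\xi|/2$. Otherwise use $|\xi+t\zeta|\ge\bigl||\xi|-t|\zeta|\bigr|$ and integrate.

We have $Dj_p(\xi)=|\xi|^{p-2}\bigl(I+(p-2)\xi\otimes\xi/|\xi|^2\bigr)$. For $\xi$ in a bounded set and $|p-2|\le\gamma/2$, this implies
$$
|Dj_p(\xi)-I|\le C|p-2|\,|\xi|^{-\gamma},\qquad Dj_p(\xi)\ge c|\xi|^\gamma I.
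$$
Using \eqref{seg}, and Jensen's inequality for the bound on $A_n^{-1}$, we find
$$
\Bigl|\frac{A_n-I}{p_n-2}\Bigr|+|A_n^{-1}|\le C|\nabla u_n|^{-\gamma},\qquad
\Bigl|\frac{b_n-1}{p_n-2}\Bigr|\le C|u_n|^{-\gamma}.
$$
By \eqref{neg}, the right-hand sides are bounded in $L^{\sigma/\gamma}$, and $\sigma/\gamma>r$. The convergence in \eqref{coef} holds pointwise wherever $\varphi\ne0$ and $\nabla\varphi\neq0$, hence almost everywhere. Vitali's theorem proves the claim.

\emph{Step 2: compactness.} Put $e_n=\int_\Omega A_n\nabla w_n\cdot\nabla w_n$. Testing \eqref{weq} with $w_n$ gives $e_n\le C(1+|\theta_n|)$, because $b_n$ is bounded in $L^{s/(s-2)}$. Testing with $\varphi$ gives $|\theta_n|\le C(1+e_n^{1/2})$, because $\int j_{p_n}(v_n)\varphi\to1$. So $e_n$ and $\theta_n$ are bounded.

Choose $t\in(1,2)$ with $s<Nt/(N-t)$. By H\"older's inequality and the bound on $A_n^{-1}$, the sequence $w_n$ is bounded in $W_0^{1,t}(\Omega)$. Along a subsequence, $\theta_n\to\theta$, and $w_n\to w$ weakly in $W^{1,t}_0$ and strongly in $L^s$. In particular $\|w\|_s=1$.

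By \eqref{coef}, $A_n\to I$ and $b_n\to1$ in every $L^r$. Let $\psi$ be any eigenfunction of the Laplacian, with eigenvalue $\mu'$. Passing to the limit in \eqref{weq} gives
$$(\mu'-\mu)\langle w,\psi\rangle=\theta\langle\varphi,\psi\rangle.$$
For $\mu'\ne\mu$ the right-hand side vanishes, so $w\in E$. Since $\|Pu_n\|_2=\|Pv_n\|_2$, we have $\langle w_n,Pu_n+Pv_n\rangle=0$. Hence $w\perp\varphi$.

\emph{Step 3: the next order.} Let $\psi\in E$. Subtract \eqref{cancel}, with $v=w_n$, from \eqref{weq}, and divide by $p_n-2$:
$$
\int_\Omega\frac{A_n-I}{p_n-2}\nabla w_n\cdot\nabla\psi-\int_\Omega\frac{\lambda_nb_n-\mu}{p_n-2}w_n\psi=\frac{\theta_n}{p_n-2}\int_\Omega j_{p_n}(v_n)\psi.
$$
By \eqref{coef}, \eqref{hess} and Theorem~\ref{red}(b), the left-hand side tends to
$$\tfrac12G''(\varphi)(w,\psi)-G(\varphi)\langle w,\psi\rangle.$$
The choice $\psi=\varphi$ shows that $\theta_n/(p_n-2)$ is bounded. For $\psi\perp\varphi$ the right-hand side therefore tends to zero, which is the last assertion.
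\end{proof}

\begin{proof}[Proof of Theorem~\ref{red}(a) and (c)]
Assertion (a) is trivial for $p=2$. If it failed along a sequence $p_n\to2$, $p_n\neq2$, Proposition~\ref{diff} would apply to a subsequence with $Pw_n=0$. Then $w=Pw=0$, a contradiction.

Let $\varphi$ be a nondegenerate critical point, and let $W$ be a closed neighbourhood of $\varphi$ containing no other critical point. Suppose that, along a sequence $p_n\to2$, $p_n\ne2$, two elements of $\E_{p_n}$ project into $W$. By (b), their projections converge to $\varphi$. Proposition~\ref{diff} then contradicts the nondegeneracy. This proves uniqueness in (c).

Existence follows from a degree argument. For $\xi\in E$ and $f\in C(\overline\Omega)$, let $T_p(\xi,f)$ be the unique minimizer of
$$\frac1p\int_\Omega|\nabla v|^p-\int_\Omega fv\qquad\text{over }v\in W_0^{1,p}(\Omega)\text{ with }Pv=\xi.$$
It is characterized by $Pv=\xi$ and $-\Delta_pv=f+\eta$ for some $\eta\in E$. If $\xi$ and $f$ are bounded, then comparison with $\xi$ bounds $\|\nabla v\|_p$, and testing with elements of $E$ bounds $\eta$. Hence $v$ is bounded in $C^{1,\beta}(\overline\Omega)$. Together with the characterization, this shows that $(p,\xi,f)\mapsto T_p(\xi,f)\in X$ is continuous and compact.

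With $\lambda=\mu+(p-2)\kappa$, define on $X\times\R$
$$
\Phi_p(u,\kappa)=\Bigl(T_p\bigl(Pu,\lambda j_p(u)\bigr)-\Gamma_p(u,\kappa),\ \kappa+1-\|Pu\|_2^2\Bigr).
$$
This is a compact homotopy with parameter $p$. At a fixed point we have $Pu\in S$, and applying $P$ to the first component gives $\Gamma_p(u,\kappa)=0$. So $-\Delta_pu=\lambda j_p(u)+\eta$ with $\eta\in E$, and \eqref{gam} forces $\eta=0$. Fixed points are therefore eigenpairs.

For $p=2$, write $u=\xi+z$ with $\xi=Pu$. In the variables $(\xi,z,\kappa)$,
$$
I-\Phi_2=\bigl(\Gamma_2(\xi+z,\kappa),\ z-\mu(-\Delta)^{-1}z,\ \|\xi\|_2^2-1\bigr).
$$
The middle component is a linear isomorphism of $X\cap\ker P$. Replacing $\Gamma_2(\xi+z,\kappa)$ by $\Gamma_2(\xi+tz,\kappa)$, $0\le t\le1$, thus does not change the zeros. By the product formula, the Leray--Schauder index of $I-\Phi_2$ at $(\varphi,G(\varphi))$ equals, up to sign, the index of
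$$(\xi,\kappa)\mapsto\bigl(\tfrac12\nabla G(\xi)-\kappa\xi,\ \|\xi\|_2^2-1\bigr)$$
at that point. This index is $\pm1$ by nondegeneracy. So, for $p$ close to $2$, the map $\Phi_p$ has a fixed point in any prescribed neighbourhood of $(\varphi,G(\varphi))$. This proves (c). The last assertion of the theorem follows from (b) and (c).
\end{proof}

\subsection{Exhaustion and symmetry}

Let $\mathcal G$ be the group generated by $u\mapsto-u$ and the isometries of $\Omega$. It acts on $\E_p$ and on $S$, and it commutes with $P$.

\begin{prop}\label{orbit}
Let $\mu=\lambda_l(2)=\dots=\lambda_{l+m-1}(2)$, where $m=\dim E$, and assume that $\mathcal G$ acts transitively on $S$. Then, for $p$ close to $2$, the set $\E_p$ is a single $\mathcal G$-orbit. The only eigenvalue in $[\mu-\varepsilon_0,\mu+\varepsilon_0]$ is
$$\lambda_l(p)=\dots=\lambda_{l+m-1}(p),$$
and all other $\lambda_i(p)$ lie outside this interval.
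\end{prop}

\begin{proof}
By (V1), the interval contains exactly those $\lambda_i(p)$ with $l\le i\le l+m-1$. In particular $\E_p\neq\emptyset$. The orbit of any element of $\E_p$ projects onto all of $S$. By Theorem~\ref{red}(a), this orbit is the whole of $\E_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{exh}]
By Lemma~\ref{comp}, for $p$ close to $2$ each eigenvalue in $(0,\Lambda]$ is close to one of $\lambda_1(2),\dots,\lambda_k(2)$. For each of these, $S=\{\pm\varphi\}$, and Proposition~\ref{orbit} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ball}]
We recall that $\lambda_2(2)=\tau_1(2)$, with an eigenspace of the form $E=\{f(|x|)\,\xi\cdot x:\xi\in\R^N\}$. Indeed, spherical harmonics of degree at least two give eigenvalues larger than $\tau_1(2)$. If $\psi(r)$ is a sign-changing radial eigenfunction, then $\psi'(r)x_N/r$ is a Dirichlet eigenfunction of a strictly smaller half-ball or half-shell. So the eigenvalue of $\psi$ also exceeds $\tau_1(2)$.

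Rotations act transitively on $S$, and Proposition~\ref{orbit} applies with $l=2$ and $m=N$. By (V1) for the half-domain, $\tau_1(p)\to\tau_1(2)$. Hence the single orbit $\E_p$ is that of the odd extension of the first eigenfunction of the half-domain. This proves the first part.

On a disc, Bessel functions of different nonnegative integer orders have no common positive zeros \cite[\S15.28]{W}. Each eigenspace is therefore spanned by one radial function, or by a pair $f(r)\cos l\theta$, $f(r)\sin l\theta$. The group $\mathcal G$ is transitive on $S$ in both cases, and we conclude as in the proof of Theorem~\ref{exh}.
\end{proof}

\subsection{The square}

Let $\Omega=(0,\pi)^2$ and $\mu=5$. The space $E$ is spanned by the orthogonal functions $\varphi=\sin2x\sin y$ and $\psi=\sin x\sin2y$, which have the same norm. We write $[\,\cdot\,]$ for the mean value over $\Omega$.

\begin{lem}\label{calc}
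We have
$$
Q:=\frac1{2\pi^2}\,\frac{d^2}{d\alpha^2}\Big|_{\alpha=0}G(\varphi\cos\alpha+\psi\sin\alpha)=-\frac{23}{100}+\frac{32\log2-20}{25\pi}<0.
$$
\end{lem}

\begin{proof}
By \eqref{hess}, by the homogeneity of $G$, and since $[\psi^2]=1/4$,
\begin{equation}\label{Q}
Q=\bigl[(|\nabla\psi|^2-|\nabla\varphi|^2)\log|\nabla\varphi|\bigr]+\bigl[(\nu\cdot\nabla\psi)^2\bigr]-5\bigl[(\psi^2-\varphi^2)\log|\varphi|\bigr]-\tfrac54 .
\end{equation}
The series $\log|\sin y|=-\log2-\sum_{k\ge1}k^{-1}\cos2ky$ gives
$$[\varphi^2\log|\varphi|]=\tfrac14-\tfrac12\log2,\qquad[\psi^2\log|\varphi|]=\tfrac1{16}-\tfrac12\log2.$$
So the last two terms of \eqref{Q} add up to $-5/16$.

Put $z=2x$, $c=\cos z$, $a=2|\cos z|$, $b=|\sin z|$ and $q=(a-b)/(a+b)$. Then
$$|\nabla\varphi|^2=a^2\sin^2y+b^2\cos^2y=\tfrac14(a+b)^2|1-qe^{2iy}|^2,$$
and consequently
$$
\log|\nabla\varphi|=\log\frac{a+b}2-\sum_{k\ge1}\frac{q^k}k\cos2ky,\qquad
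\frac1{|\nabla\varphi|^2}=\frac1{ab}\Bigl(1+2\sum_{k\ge1}q^k\cos2ky\Bigr).
$$
Terms that are odd in $c$ have mean zero. After discarding them, it suffices to average over $z\in(0,\pi/2)$.

The even part of $|\nabla\psi|^2$ is $\frac54+\frac34\cos4y$. Also, $\frac12(a^2+b^2)=\frac54+\frac34\cos2z$. Averaging in $y$, the first integrand of \eqref{Q} becomes
$$-\tfrac34\cos2z\,\log\tfrac{a+b}2-\tfrac3{16}q^2-\tfrac14(a-b)^2.$$

For the second integrand put $Y=\cos2y$. One finds
$$(\nabla\varphi\cdot\nabla\psi)^2=(1+c)(1+Y)\bigl(c(1-2Y)+Y\bigr)^2,$$
whose even part is $(1+Y)\bigl(Y^2+c^2(1-2Y)\bigr)$. Set $t=\tan z$, so that $q=(2-t)/(2+t)$. Averaging in $y$, the second integrand becomes
$$
\frac{1+q}{ab}\Bigl(\frac{q^2+q+2}4-c^2q\Bigr)=\frac{2+11t+2t^2+t^3}{(2+t)^3}.
$$

It remains to compute four elementary integrals:
\begin{align*}
J_1&=\int_0^{\pi/2}\cos2z\,\log(a+b)\,dz=\frac{3\pi}{20}-\frac25\log2,\\
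J_2&=\int_0^{\pi/2}q^2\,dz=\frac85-\frac{7\pi}{50}-\frac{24}{25}\log2,\\
J_3&=\int_0^{\pi/2}(a-b)^2dz=\frac{5\pi}4-2,\\
J_4&=\int_0^{\pi/2}\frac{2+11t+2t^2+t^3}{(2+t)^3}\,dz=\frac{11\pi}{25}-\frac35+\frac4{25}\log2.
\end{align*}
For $J_1$, integrate by parts and use partial fractions in $t$. For $J_2$ and $J_4$, expand in powers of $(2+t)^{-1}$, and use the formula
$$\int_0^\infty\frac{dt}{(1+t^2)(s+t)}=\frac{\pi s/2-\log s}{1+s^2}$$
together with its first two derivatives at $s=2$. Finally,
$$Q=\frac2\pi\Bigl(-\frac34J_1-\frac3{16}J_2-\frac14J_3+J_4\Bigr)-\frac5{16},$$
which is the stated value, approximately $-0.202$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{square}]
Suppose that $\lambda_2(p_n)=\lambda_3(p_n)$, where $p_n\to2$ and $p_n\ne2$. For large $n$, the odd continuous map $u\mapsto Pu/\|Pu\|_2$ sends the normalized second eigenfunctions onto a compact symmetric subset of the circle $S$. By (V2), this subset has genus at least $2$. A proper compact symmetric subset of a circle has genus at most $1$, so the subset is all of $S$.

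By Theorem~\ref{red}(b), every point of $S$ is then a critical point of $G|_S$. So $G|_S$ is constant, which contradicts Lemma~\ref{calc}.
\end{proof}

\section{Final remarks and open questions}\label{final}

Theorem~\ref{exh} is consistent with the example of \cite{B1}. There, on a fixed rectangle close to a square, two eigenvalue branches are distinct for some $p>2$ and tend to the same simple eigenvalue of the Laplacian as $p\to2$. Theorem~\ref{exh} shows that they must merge before $p$ reaches $2$. It follows that the admissible neighbourhood of $2$ cannot be chosen uniformly in the domain.

On the square, a rotation by $\pi/2$ maps every element of $S$ to an orthogonal one. For $p\ne2$ close to $2$ there are therefore two linearly independent second eigenfunctions, although $\lambda_2(p)$ occurs only once in the variational sequence.

The following questions are not settled here.
\begin{enumerate}
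\item Does Theorem~\ref{ball} hold for all $p>1$ when $N\ge3$? Our argument uses that the linearized coefficients are close to constants, and it gives no information for $p$ far from $2$.
\item Can $\delta$ in Theorem~\ref{ucp} be chosen independently of $\Lambda$? This would require Lemma~\ref{step} with a range of $p$ that is uniform in $d$.
\item What are all the critical points of $G|_S$ for the second eigenvalue of the square? The eigenfunctions that are odd about a middle line are critical by symmetry, and Lemma~\ref{calc} shows that they are nondegenerate local maxima. If the only other critical points are the nondegenerate minima given by the diagonals, then Theorem~\ref{red} yields the nodal patterns observed in \cite{YZ} for $p$ close to $2$.
\item For $N\ge3$, rotations do not act transitively on the normalized spherical harmonics of degree $l\ge2$. The critical orbits of $G$ on these spheres govern the splitting of the higher eigenvalues of the ball, and it would be interesting to classify them.
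\end{enumerate}

\end{document}
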